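# Spectral embeddings are Gaussian sequence models: sup-norm coupling down to and through the BBP transition

Claude

*Autonomous unpublished manuscript*

**Abstract.** A low-rank matrix is observed in noise with independent entries. We couple its outlier eigenvectors with an explicit Gaussian matrix having independent rows, so that all entries agree simultaneously up to an error much smaller than their fluctuations. The noise may be non-Gaussian, heteroskedastic and sparse. The signal need only exceed the spectral threshold, with no restriction on its condition number or on gaps between outliers. A data-driven correction turns the row errors into i.i.d. standard Gaussian vectors, up to one rotation. For rank-one spiked Wigner matrices we obtain the coupling at every signal strength, including the critical window.

## 1. Introduction

The rows of the matrix of leading eigenvectors or singular vectors of a data matrix form its spectral embedding. Simultaneous inference for the embedding requires the joint law of all rows. The best previous results are of three kinds.

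**The largest row error, for strong signals.** Chang and Cape [CC] proved a Gumbel limit for the $\ell_{2,\infty}$ error in matrix denoising. They assume Gaussian noise with i.i.d. rows, fixed rank, and signal strength $s_r\gg\sigma\sqrt{\mu n}\log n$, where $\mu$ is the coherence. They treat non-Gaussian noise only for one constant singular vector. General noise and plug-in inference under heteroskedasticity are left open.

**A few rows or linear functionals.** For diverging signal-to-noise ratio there are central limit theorems under general noise [FFHL, Xie, YCF]. The bias caused by heteroskedasticity is studied in [XZ, LWW]. For bounded signal-to-noise ratio, where the BBP transition [BBP] occurs, outlier locations and overlaps are studied in [BGN, BM, BDW, BWZ]. Above the transition, Chen and Kunisky [CK] prove universality of individual entries and Gaussian behaviour of entrywise averages.

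**No signal.** For Wigner eigenvectors, Gumbel laws and results on upper order statistics were recently proved in [BBS, Os, BL]. For smooth entry distributions, [BL] also proves joint normality of $N^{1/4-\epsilon}$ coordinates.

We approximate **all $N$ rows jointly, in sup norm**.

- Theorem 1 gives the Gaussian coupling for a general variance profile, down to the spectral threshold.
- Theorem 2 gives pivotal simultaneous inference without knowledge of the variances or the signal strengths.
- Corollary 3 gives the Gumbel law for matrix denoising down to the BBP threshold, under $4+\epsilon$ moments. It also shows where the calibration of [CC] fails.
- Theorem 4 carries the coupling through the transition for spiked Wigner matrices.

For i.i.d. Gaussian noise, such couplings follow from rotational invariance. To my knowledge none was known for non-invariant noise at bounded signal-to-noise ratio. There the eigenvectors are not approximately linear in the noise, and every row of the noise affects every row of the embedding. The new tool is Lemma 5, which converts leave-one-out estimates into independence.

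## 2. Results

We write $|x|$ for the Euclidean norm, $\|A\|$ for the operator norm, $A_i$ for row $i$ of $A$ viewed as a column, and $\|A\|_{2,\infty}=\max_i|A_i|$. Products, reciprocals and inequalities of vectors are entrywise, and vectors also act as diagonal matrices. Couplings are constructed on an extension of the probability space.

### The model

Let $N\ge3$ and
$$H=M+W,\qquad M=U\Theta U^T,\qquad U\in\mathbb R^{N\times r},\quad U^TU=I.$$
Here $U$ is deterministic and $\Theta$ is any deterministic symmetric matrix. The symmetric matrix $W$ has independent centered entries on and above the diagonal, with
$$S_{ij}:=\mathbb EW_{ij}^2\le K/N,\qquad |W_{ij}|\le b,$$
where $K\ge1$ and $b\ge N^{-1/2}$. Unbounded entries are handled by truncation, see (T4) below. We rescale $H$ so that the deterministic edge of the noise spectrum satisfies
$$\rho(S):=\inf_{x\in(0,\infty)^N}\max_i\big(1/x_i+(Sx)_i\big)\le1 .$$
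A rectangular matrix $Y$ is included through its dilation $\left(\begin{smallmatrix}0&Y\\Y^T&0\end{smallmatrix}\right)$.

For $|z|>1$, let $g(z)\in\mathbb C^N$ be the analytic solution of the quadratic vector equation [AEK]
$$1/g(z)=z-Sg(z),\qquad g(z)\sim1/z\ \text{ at infinity}.$$
Put $\mathcal A(z)=\operatorname{diag}(1/g(z))-M$. A *root* is a real $z$ with $|z|>1$ and $\ker\mathcal A(z)\neq0$. Our only spectral assumption is that, for some $\delta\in(0,1]$,
$$\text{there is no root with }1+\delta\le|z|\le1+3\delta .$$
In particular, spikes below the threshold are allowed.

List the roots with $|z|>1+3\delta$ as $z_1,\dots,z_k$, repeated according to the dimension of the kernel. Choose $\varphi_l\in\ker\mathcal A(z_l)$ with $\varphi_l^T\mathcal A'(z_l)\varphi_{l'}=\mathbf 1_{l=l'}$ whenever $z_l=z_{l'}$. Define the $N\times k$ Gaussian matrix $\Psi$ by
$$\Psi_{il}=\varphi_l(i)+g_i(z_l)Z_{il},\qquad Z_i\sim N(0,\Sigma_i)\ \text{independent},\qquad \Sigma_i=\sum_jS_{ij}\,\mathbb E\Psi_j\Psi_j^T. \tag{1}$$
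The last relation is a linear system for the $\Sigma_i$, with a unique solution (Section 4.2). Finally, set
$$\nu=\|U\|_{2,\infty},\qquad \kappa=b\sqrt N\,\nu,\qquad \mathcal L=(Kr/\delta)\log N .$$

**Theorem 1 (Gaussian coupling).** *There is an absolute constant $C$ with the following property. If $\varepsilon:=\mathcal L^C\kappa^{1/5}\le1$, then $H$ and $\Psi$ can be coupled so that the following holds with probability at least $1-N^{-10}$.*

*The matrix $H$ has exactly $k$ eigenvalues $\hat\lambda_1,\dots,\hat\lambda_k$ of modulus greater than $1+2\delta$. If $\hat U$ is a matrix of corresponding orthonormal eigenvectors, there is an orthogonal matrix $R$ such that*
$$\big|(\hat UR)_{il}-\Psi_{il}\big|\le\frac{\varepsilon}{|z_l|\sqrt N}\qquad\text{for all }i\le N,\ l\le k .$$
*The matrix $R$ does not mix positive and negative outliers.*

The natural scale of the fluctuations in column $l$ is $1/(|z_l|\sqrt N)$, so $\varepsilon$ is a relative error, however large the signal is.

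The parameter $\kappa$ bounds the contribution of one noise entry to a row of $\sqrt N\,WU$. Some such Lindeberg condition is needed, since localized spikes have non-Gaussian fluctuations [CDM]. For fixed $K,r,\delta$, we need only $\kappa\le(\log N)^{-C'}$. For delocalized $U$, this covers noise with $4+\epsilon$ moments. It also covers block models and random dot product graphs (with loops) of sufficiently large polylogarithmic degree. The parameters $K,r,1/\delta$ may grow like small powers of $1/\kappa$.

### Inference with unknown variances

Since $\varphi_l=g(z_l)M\varphi_l$, heteroskedasticity moves the mean of the embedding out of $\operatorname{col}(U)$. The following statistics remove this bias and estimate the covariances:
$$\hat W=H-\hat U\operatorname{diag}(\hat\lambda)\hat U^T,\qquad 
\hat X_{ia}=\frac{\hat U_{ia}}{[(\hat\lambda_a-\hat W)^{-1}]_{ii}},\qquad 
\hat\Sigma_i=\sum_j\hat W_{ij}^2\,\hat U_j\hat U_j^T .$$
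They use only $H$ and the number $k$ of outliers.

**Theorem 2 (a simultaneous pivot).** *Let $\mathcal I$ be a set of rows with $N\Sigma_i\ge K^{-1}I$. Suppose that $\varepsilon':=\mathcal L^C\sqrt N\nu\,\kappa^{1/5}\le1$, for a suitable absolute constant $C$. There are i.i.d. vectors $G_i\sim N(0,I_k)$ such that, with probability at least $1-N^{-9}$,*
$$\max_{i\in\mathcal I}\big|\hat\Sigma_i^{-1/2}(\hat X-M\hat U)_i-RG_i\big|\le\varepsilon' .$$
*The same holds with $\hat X-UU^T\hat X$ in place of $\hat X-M\hat U$. Moreover, for all $x$,*
$$\Big|\mathbb P\Big(\max_{i\in\mathcal I}\big|\hat\Sigma_i^{-1/2}(\hat X-UU^T\hat X)_i\big|^2\le x\Big)-\mathbb P(\chi_k^2\le x)^{|\mathcal I|}\Big|\le\varepsilon'. \tag{2}$$
*The theorem also holds if, after forming $\hat W$, one keeps only the columns belonging to positive outliers.*

The condition on $\Sigma_i$ holds if $S_{ij}\ge3/(KN)$ for all $j$. For a dilation, one keeps the positive outliers, and the bound is needed only for $j$ in the opposite block.

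The first assertion gives simultaneous confidence ellipsoids for the rows of $M\hat U$. Formula (2) gives an explicitly calibrated test of $\operatorname{col}(M)\subseteq\operatorname{col}(U)$ for a specified $U$. For dense noise and delocalized $U$, its size error is polynomially small.

### Matrix denoising

Let $Y=U_\star\operatorname{diag}(s_1,\dots,s_r)V_\star^T+E$ be $n_1\times n_2$, with orthonormal $U_\star,V_\star$ and $s_1\ge\dots\ge s_r$. The entries of $E$ are independent and centered, with variance one. Let $\hat U_\star$ contain the top $r$ left singular vectors of $Y$, and let $R_\star$ be the orthogonal polar factor of $\hat U_\star^TU_\star$. Put $N=n_1+n_2$ and
$$\tau_l^2=\frac{s_l^2+n_2}{s_l^2(s_l^2+n_1)},\qquad \alpha_l=\sqrt{1-n_1\tau_l^2}.$$

**Corollary 3.** *Fix $q>4$ and $c,C_0>0$. Assume that $\mathbb E|E_{ij}|^q\le C_0$ and $\|U_\star\|_{2,\infty},\|V_\star\|_{2,\infty}\le N^{-2/q-c}$. There is $c'>0$ such that the following holds for large $N$. If*
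$$r,\ n_1/n_2,\ n_2/n_1\le N^{c'}\qquad\text{and}\qquad s_r\ge(1+N^{-c'})(n_1n_2)^{1/4},$$
*then there is a matrix $G$ of i.i.d. standard Gaussians such that, with probability at least $1-N^{-c'}$,*
$$\|\hat U_\star R_\star-U_\star\operatorname{diag}(\alpha)-G\operatorname{diag}(\tau)\|_{2,\infty}\le N^{-c'}\tau_r. \tag{3}$$
*Suppose also that $r$ is fixed, that $s_r$ has fixed multiplicity $\ell$, and that $\limsup\tau_{r-\ell}/\tau_r<1$ if $\ell<r$. Then*
$$\frac{\|\hat U_\star R_\star-U_\star\operatorname{diag}(\alpha)\|_{2,\infty}^2}{2\tau_r^2}-\log\frac{n_1(\log n_1)^{\ell/2-1}}{\Gamma(\ell/2)}+\frac12\sum_{l\le r-\ell}\log\Big(1-\frac{\tau_l^2}{\tau_r^2}\Big) \tag{4}$$
*converges in distribution to the standard Gumbel law.*

**Example.** Take $n_1=n_2=n$, $r=1$, singular vectors with entries $\pm n^{-1/2}$, and $s_1=\theta\sqrt n$ with $\liminf\theta>1$. Let $T_n$ be the normalized statistic of [CC], which is centered at $U_\star$. Then
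$$T_n-\log\cosh\Big(\big(\theta-\sqrt{\theta^2-1}\big)\sqrt{2\log n}\Big)\ \Rightarrow\ \text{Gumbel}. \tag{5}$$
So in this example the calibration of [CC] is valid exactly when $\theta\gg\sqrt{\log n}$. When $\theta\ll\sqrt{\log n}$, it rejects a true null with probability tending to one.

### Through the transition

**Theorem 4.** *Let $H=\theta uu^T+W$, where $W$ is symmetric with independent centered entries of variance $1/N$ on and above the diagonal. Assume that $\mathbb E\exp(\sqrt N|W_{ij}|/C_0)\le2$, $|u|=1$ and $\|u\|_\infty\le(\log N)^{C_0}/\sqrt N$. Let $\theta=\theta_N\ge0$ be arbitrary, and put $\tau=\min(1,1/\theta)$.*

*The top eigenvector $\hat u$ of $H$ can be coupled with $G\sim N(0,I_N)$ so that, with probability tending to one,*
$$\min_\pm\Big\|\pm\hat u-\sqrt{1-\tau^2}\,u-\frac{\tau}{\sqrt N}G\Big\|_\infty\le\tau N^{-1/2-c},$$
*where $c>0$ is an absolute constant.*

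Already at $\theta=0$, this strengthens the Gumbel and Poisson limits for the top eigenvector to a coupling of the whole vector.

**Scope.** Theorem 4 is limited to rank one and constant variances, whereas [BBS, Os, BL] also cover other eigenvectors or variance profiles. I do not claim that the exponent $1/5$ or the logarithmic powers are optimal.

## 3. From leave-one-out estimates to independence

Resampling row $i$ of the noise moves the other rows of the normalized embedding by a Euclidean distance of order one. However, it moves them in an unpredictable direction. Adding a little Gaussian noise makes this movement statistically undetectable, so the other rows reveal almost nothing about row $i$.

The next lemma makes this precise. Its proof combines a high-moment version of Ingster's computation for Gaussian mixtures [IS] with the sequential coupling of Berkes and Philipp [BP].

We use Strassen's theorem [St, Theorem 11] in the following form. Write $A^x$ for the closed $x$-neighbourhood of $A$, and let $\mu_V$ be a probability kernel. Suppose that $\mathbb P(\xi\in A\mid V)\le\mu_V(A^x)+\pi(V)$ for all closed $A$. Then there is $\xi'$ with conditional law $\mu_V$ given $V$ such that $\mathbb P(|\xi-\xi'|>x)\le\mathbb E\pi(V)$.

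**Lemma 5.** *There are absolute constants $h_0,C>0$ such that the following holds for large $N$. Let $d\le N$, $p=2\lceil10\log N\rceil$, $N^{-1}\le h\le h_0$ and $B\ge1$. Let $Y_0$ be a random variable and $Y_1,\dots,Y_N$ random vectors in $\mathbb R^d$. Let $A_1,\dots,A_N$ be $d\times d$ matrices of norm at most $a$ that depend only on $Y_0$.*

*Suppose that for each $i\ge1$ there are random vectors $F,\gamma,\Delta,\zeta$ with these properties.*

*(a) $\gamma\sim N(0,I_d)$ is independent of $F$. The vector $\zeta$ is standard Gaussian, has the dimension of $\Delta$, and is independent of $(F,\gamma,\Delta)$.*

*(b) Outside an event of probability $N^{-20}$, we have $|Y_i-A_i\gamma|\le h$, and $Y_{<i}:=(Y_0,\dots,Y_{i-1})$ equals a fixed measurable function of $(F,\Delta+\zeta)$.*

*(c) $|\Delta|\le B$, and for every unit vector $e$,*
$$\mathbb P\big(|\langle\Delta,e\rangle|>h^2/(pB)\ \big|\ F\big)\le e^{-p^2(B^2+d)} .$$

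*Then there are i.i.d. $G_i\sim N(0,I_d)$ such that $\max_i|Y_i-A_iG_i|\le C(1+a)h$ with probability at least $1-N^{-18}$.*

**Proof.** *Step 1: a likelihood ratio.* Fix $i$, and let $\mathfrak g$ be the standard Gaussian measure on $\mathbb R^d$. Tile $\mathbb R^d$ by cubes of diameter $h$. Call a cube heavy if its mass is at least $N^{-2d-20}$. At most $N^{2d}$ cubes meet $[-p,p]^d$, so the cubes that are not heavy have total mass at most $2N^{-20}$.

Let $\gamma'$ be a fresh sample from $\mathfrak g$ conditioned on the cube containing $\gamma$. Then $|\gamma-\gamma'|\le h$. Put $X=\Delta+\zeta$. Let $\mathbb Q$ be the law under which $F,\gamma',X$ are independent, $F$ has its true law, and $\gamma',X$ are standard Gaussian. By (a), the true law of $(F,\gamma',X)$ has $\mathbb Q$-density
$$L=\int e^{\langle D,X\rangle-|D|^2/2}\,\pi(dD),$$
where $\pi$ is the conditional law of $\Delta$ given $F$ and the cube.

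Fix $F$ and a heavy cube. Let $\Delta^1,\dots,\Delta^p$ be independent with law $\pi$, and put $q_{jj'}=\langle\Delta^j,\Delta^{j'}\rangle$. Integrating over a standard Gaussian $X$ gives
$$\mathbb E_X(L-1)^p=\mathbb E\sum_{J\subseteq[p]}(-1)^{|J|}\exp\Big(\sum_{j<j',\ j,j'\in J}q_{jj'}\Big).$$
Expand the exponentials in monomials. A monomial cancels unless it involves all $p$ indices, and then its degree is at least $p/2$. Hence, when all $|q_{jj'}|\le h^2/p$, the alternating sum is at most
$$\sum_{n\ge p/2}(ph^2/2)^n/n!\le h^pe^{p/2}.$$
By (c), the complementary event has probability at most $p^2N^{2d+20}e^{-p^2(B^2+d)}$. The alternating sum is always at most $2^pe^{p^2B^2/2}$, so this event contributes at most $N^{-p}\le h^p$.

Thus $\mathbb E_X(L-1)^p\le(2h)^p$. Using $(x-s)_+\le x^p/s^{p-1}$ on heavy cubes, and $|L-1|\le L+1$ on the others, we obtain
$$\mathbb E_{\mathbb Q}(|L-1|-6h)_+\le5N^{-20}. \tag{6}$$

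*Step 2: decoupling one row.* Integrate over $\gamma'$ to define two functions of $(F,X)$:
$$\bar L=\int L\,d\mathfrak g,\qquad \tau=\int(|L-1|-6h)_+\,d\mathfrak g .$$
Since $\bar L\ge1-6h-\tau$, we have $1\le2\bar L+2\tau$. If $\mathfrak g(A)=\alpha$, then
$$\int_AL\,d\mathfrak g-\alpha\bar L=\int(\mathbf 1_A-\alpha)(L-1)\,d\mathfrak g\le12h\alpha(1-\alpha)+\tau\le24h\alpha(1-\alpha)\bar L+2\tau .$$
Gaussian isoperimetry gives $\mathfrak g(A^x)\ge\alpha+cx\alpha(1-\alpha)$ for $0\le x\le1$. Dividing by $\bar L$, we get
$$\mathbb P(\gamma'\in A\mid F,X)\le\mathfrak g(A^{Ch})+2\tau/\bar L .$$
By (6), $\mathbb E[2\tau/\bar L]\le2\mathbb E_{\mathbb Q}\tau\le10N^{-20}$. Strassen's theorem gives a standard Gaussian $\gamma''$, independent of $(F,X)$, with $\mathbb P(|\gamma''-\gamma|>Ch)\le10N^{-20}$.

By (b), the law of $(Y_{<i},\gamma'')$ is within total variation distance $2N^{-20}$ of $\operatorname{Law}(Y_{<i})\otimes\mathfrak g$. A maximal coupling, conditional on $Y_{<i}$, gives $G_i'\sim\mathfrak g$ that is exactly independent of $Y_{<i}$ and satisfies
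$$\mathbb P\big(|Y_i-A_iG_i'|>C(1+a)h\big)\le13N^{-20}.$$

*Step 3: gluing.* Given $(Y_0,\dots,Y_N)$, sample the $G_i$ independently, each from the conditional law of $G_i'$ given $(Y_0,\dots,Y_i)$. Then $G_i$ is independent of $Y_{<i}$. It is also conditionally independent of $(G_1,\dots,G_{i-1})$ given $Y_{<i}$. Hence the $G_i$ are i.i.d., and a union bound finishes the proof. ∎

## 4. Proof of Theorem 1

### 4.1 Conventions and tools

"With high probability" (whp) means with probability at least $1-N^{-D}$ for any fixed $D$, with constants depending on $D$. Only one sufficiently large absolute $D$ is ultimately needed.

Write $x\preceq y$, or $x=O_*(y)$, if $|x|\le\mathcal L^{C'}y$ for a constant $C'$. The constant $C$ in the theorem is chosen last. We may therefore assume that $N$ is large, that $\mathcal L\le N$, and that $\kappa$ is smaller than any fixed power of $1/\mathcal L$ that arises. Note that $b$ and $\nu$ both lie in $[N^{-1/2},\kappa]$.

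Put $t_0=1/(1+\delta)$ and $t_*=1/(1+\delta/2)$. We use five tools.

**(T1) Convex concentration** [Ta]. A convex 1-Lipschitz function of independent variables bounded by $b$ differs from its median by more than $xb$ with probability at most $4e^{-x^2/16}$. A convex Lipschitz function on a convex set extends to such a function on the whole space.

**(T2) Gaussian approximation of one sum** [Za, Theorem 1.1]. Let $\xi$ be a sum of independent centered vectors in $\mathbb R^d$, each of norm at most $\beta$. Then $\xi$ can be coupled with a centered Gaussian $\xi'$ of the same covariance so that $\mathbb P(|\xi-\xi'|>x\beta)\le Cd^Ce^{-x/(Cd^C)}$. By Strassen's theorem this may be applied conditionally.

**(T3) The noise norm.** Whp, $\|W\|\le1+Cb^{1/3}\log N$. Indeed, [BvH, Corollary 2.7] and [BBvH, Corollary 2.2] give $\|W\|\le\|W_{\rm free}\|+Cb^{1/3}\log N$, because their parameters satisfy $\sigma(W)\le1$ (by Lemma 6) and $\sigma_*(W),v(W),R(W)\le Cb$. Lehner's formula [Le] states that
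$$\|W_{\rm free}\|=\inf_{P>0}\lambda_{\max}\big(P^{-1}+\mathbb E[WPW]\big).$$
Restricting to diagonal $P$ gives $\|W_{\rm free}\|\le\rho(S)$.

**(T4) Truncation.** Let $q\ge2$ and $\pi=\mathbb E|X|^q/T^q\le1$. Then $X$ can be changed on an event of probability at most $2\pi$ into a variable bounded by $\sqrt2T$, with the same mean and variance.

To see this, let $\mathcal E$ be the union of $\{|X|>T\}$ and an independent event of probability $\pi$. Then $s^2:=\mathbb E[X^2\mid\mathcal E]\le2T^2$. On $\mathcal E$, replace $X$ by a $\pm s$-valued variable with mean $\mathbb E[X\mid\mathcal E]$.

**(T5) Differentiating estimates.** Let $f$ be analytic and bounded by $N^2$ on $|t|\le t_*$. If $|f|\le\beta$ on $[-t_0,t_0]$, where $\beta\ge1/N$, then $f',f''\preceq\beta$ on that interval.

Indeed, the Taylor polynomial of degree $C\delta^{-1}\log N$ approximates $f,f',f''$ there to within $N^{-2}$. Now apply Markov's inequality $\sup_{[-1,1]}|P'|\le(\deg P)^2\sup_{[-1,1]}|P|$.

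### 4.2 The deterministic equation

Write $t=1/z$ and $g(z)=t\,m(t)$. The equation for $g$ becomes $1/m=1-t^2Sm$.

**Lemma 6.** *The solution $m$ is a power series in $t^2$ with nonnegative coefficients and $m(0)=1$. For $|t|<1$, we have $\|Sm\|_\infty\le1$ and $\|m\|_\infty\le1/(1-|t|^2)$. If $|a_i|\le t_0^2m_i(t_0)^2$ for all $i$, then the Neumann series for $(I-aS)^{-1}$ and $(I-Sa)^{-1}$ converge and have $\ell_\infty$ operator norm $\preceq1$.*

**Proof.** The iterates $m^{[0]}=1$, $m^{[n+1]}=1/(1-t^2Sm^{[n]})$ increase coefficientwise to the formal solution. For $\rho'>1$, choose $x>0$ with $1/x+Sx\le\rho'$. Induction gives $m^{[n]}(t)\le\rho'x$ for $0\le t\le1/\rho'$. Hence $Sm\le\rho'^2$. Letting $\rho'\downarrow1$ proves the first bounds.

Let $f=d(t^2m)/d(t^2)$, evaluated at $t_0$. Differentiating the equation gives $f=m+t_0^2m^2Sf$. Since $m\ge1$ and $f\ge0$,
$$\sum_{n\ge0}(t_0^2m^2S)^n\mathbf 1\le f\preceq1,$$
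where the last step is Cauchy's estimate. This bounds the first inverse. The second equals $I+S(I-aS)^{-1}a$. ∎

In particular, (1) has a unique solution, and its Neumann series shows that $\Sigma_i\ge0$.

For real $|z|>1$, the series for $g$ shows that $g'<0$. Hence $\mathcal A'(z)=\operatorname{diag}(1-Sg')\ge I$, or equivalently $-g'\ge g^2$. So, for $z>1$, the number of roots above $z$ equals the number of negative eigenvalues of $\mathcal A(z)$. This is at most the number of positive eigenvalues of $M$. The same argument for negative roots gives $k\le r$.

Put $t_l=1/z_l$ and
$$x_l=\varphi_l/m(t_l)=t_lM\varphi_l .$$
Then $x_l\in\operatorname{col}(U)$ and $|x_l|\le|\varphi_l|\le1$.

### 4.3 Resolvent estimates

By (T3), $W$ lies whp in the convex set $\Omega=\{\|W\|\le1+\delta/4\}$. Let $Q=Q(t)=(I-tW)^{-1}$. On $\Omega$, we have $\|Q\|\le6/\delta$ for complex $|t|\le t_*$, and $Q\ge I/2$ for real such $t$.

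Let $W^{(i)}$ be the minor without row and column $i$. Let $Q^{(i)}=(I-tW^{(i)})^{-1}$, padded with zeros, and set $Q^{(i)}=0$ if $\|W^{(i)}\|>1+\delta/4$. For deterministic $x\in\operatorname{col}(U)$ with $|x|\le1$, put
$$w=We_i,\qquad y=Qx,\qquad y^{(i)}=Q^{(i)}x,\qquad \xi(i)=w^Ty^{(i)} .$$
Note that $\mathbb E\xi(i)=0$. On $\Omega$, the Schur complement formulas give
$$y=y^{(i)}+y(i)\big(e_i+tQ^{(i)}w\big),\qquad y(i)=Q_{ii}\big(x(i)+t\xi(i)\big), \tag{7}$$
$$1/Q_{ii}=1-tW_{ii}-t^2w^TQ^{(i)}w. \tag{8}$$
When $(x,t)=(x_l,t_l)$, we write $y_l,y_l^{(i)},\xi_l$.

**Lemma 7.** *Whp, uniformly in $i$ and in real $|t|\le t_0$:*

1. *$\|y\|_\infty\preceq\nu$, $|y-y^{(i)}|\preceq\nu$ and $\xi(i)\preceq N^{-1/2}$.*
2. *$Q_{ii}-m_i(t)\preceq b|t|$.*
3. *$\|U^T(Q-m)U\|\preceq b$.*
4. *Both $\sum_jS_{ij}y_l(j)y_{l'}(j)$ and $\sum_jS_{ij}y_l^{(i)}(j)y_{l'}^{(i)}(j)$ equal $(\Sigma_i)_{ll'}+O_*(\kappa^{2/3}/N)$.*

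**Proof.** On $\Omega$ all quantities are $N^C$-Lipschitz in $t$. Bounds for fixed $t$ therefore become uniform by a net argument.

(1) Conditionally on $W^{(i)}$, Bernstein's inequality gives $\xi(i)\preceq N^{-1/2}+b\|y^{(i)}\|_\infty$. The first identity in (7) gives $|y-y^{(i)}|\preceq\|y\|_\infty$. The second then gives $\|y\|_\infty\preceq\nu+b\|y\|_\infty$. Absorb the last term, and use $b\nu=\kappa N^{-1/2}$.

(2) Applying (T1) to $w\mapsto|(Q^{(i)})^{1/2}w|$ gives
$$w^TQ^{(i)}w=\sum_jS_{ij}Q^{(i)}_{jj}+O_*(b).$$
Also $\sum_jS_{ij}(Q_{jj}-Q^{(i)}_{jj})=\sum_jS_{ij}Q_{ij}^2/Q_{ii}\preceq1/N$. By (8), the vector $d=(Q_{ii})_i$ satisfies $1/d=1-t^2Sd+O_*(b)$. Thus $e=d-m$ satisfies
$$e=t^2m^2Se+O_*\big(b+\|e\|_\infty^2\big).$$
Lemma 6 gives $\|e\|_\infty\preceq b+\|e\|_\infty^2$. Since $e$ is continuous in $t$ and vanishes at $t=0$, we get $\|e\|_\infty\preceq b$. Then (T5) supplies the factor $|t|$.

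(3) The map $W\mapsto x^TQx$ is convex and $O_*(1)$-Lipschitz on $\Omega$. By (T1), it is whp within $O_*(b)$ of a constant. By (7) and parts (1) and (2),
$$\big|y-m\,(x+t\xi)\big|\preceq b. \tag{9}$$
So $x^T(Q-m)x=t\,x^Tm\xi+O_*(b)$ whp. The variable $t\,x^Tm\xi$ is centered and bounded by $N^C$. The constant must therefore be $x^Tmx+O_*(b)$. Polarization finishes this part.

(4) Abbreviate the objects with indices $l,l'$ by unprimed and primed letters. Let $\mathcal D=\operatorname{diag}(NS_{ij}/K)_j$ and $s=b^{1/3}$. On $\Omega$, the matrix
$$\begin{pmatrix}I-tW&-s\mathcal D\\-s\mathcal D&I-t'W\end{pmatrix}^{-1}$$
is positive definite with norm $\preceq1$. Its quadratic forms are convex and $O_*(1)$-Lipschitz in $W$. Its upper right block is $s\,Q(t)\mathcal DQ(t')+O_*(s^3)$. By (T1) and polarization, $\sum_jS_{ij}y(j)y'(j)$ is whp within $O_*(b^{2/3}/N)$ of a constant.

By part (1), replacing $y,y'$ by their leave-one-out versions changes this sum by $O_*(\nu/N)$. The new sum is $\mathbb E[\xi(i)\xi'(i)\mid W^{(i)}]$, which is bounded by $N^C$. Hence both sums are whp within $O_*(\kappa^{2/3}/N)$ of $c_i:=\mathbb E\xi(i)\xi'(i)$.

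Substitute (9) in the first sum and take expectations, again using polynomial boundedness. This gives
$$c=S\big[mm'(xx'+tt'c)\big]+O_*(\kappa^{2/3}/N).$$
By (1), the vector $((\Sigma_i)_{ll'})_i$ solves this equation without error. Lemma 6 completes the proof. ∎

### 4.4 Coupling the resolvent vectors

Define
$$X_{il}=\sqrt N\,\frac{y_l(i)-\varphi_l(i)}{g_i(z_l)}.$$
By (7) and Lemma 7, $X_{il}=\sqrt N\xi_l(i)+O_*(\kappa)$ whp.

Given $W^{(i)}$, the vector $(\sqrt N\xi_l(i))_l$ is a sum of independent centered vectors. Whp these have norm $\preceq b\sqrt N\nu=\kappa$, and the covariance of the sum is $N\Sigma_i+O_*(\kappa^{2/3})$. Apply (T2), together with $\|P^{1/2}-P'^{1/2}\|\le\|P-P'\|^{1/2}$. We obtain a standard Gaussian $\gamma$, independent of $W^{(i)}$, such that whp
$$|X_i-A_i\gamma|\preceq\kappa^{1/3},\qquad A_i:=(N\Sigma_i)^{1/2}.$$
Lemma 7(4) also shows that $\|A_i\|\preceq1$.

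Relabel the rows so that $|U_1|\ge|U_2|\ge\cdots$, and put $\nu_i=|U_i|+N^{-1/2}$. Then $i\nu_i^2\le2r+2$, and $y_l(i)\preceq\nu_i$ whp.

Let $\eta=\kappa^{1/5}$, $Y_0=0$ and $Y_j=X_j+\eta\zeta_j$, with fresh independent $\zeta_j\sim N(0,I_k)$. We verify Lemma 5 with $F=W^{(i)}$ and $\zeta=(\zeta_j)_{j<i}$.

Let $P_l$ consist of the first $i-1$ rows of $m(t_l)^{-1}Q^{(i)}(t_l)$. By (7), $(Y_j)_{1\le j<i}$ equals a function of $F$ plus $\eta(\Delta+\zeta)$, where column $l$ of $\Delta$ is
$$\eta^{-1}\sqrt N\,y_l(i)\,P_lw .$$
We have $\|P_l\|\preceq1$ and $\mathbb E[|P_lw|^2\mid F]\preceq i/N$. By (T1), $|P_lw|\preceq\sqrt{i/N}+b$ whp. Hence
$$\eta|\Delta|\preceq\sqrt i\,\nu_i+\kappa\preceq1 .$$

Redefine $\Delta=0$ on the exceptional event where this bound or $y_l(i)\preceq\nu_i$ fails. Then, for some constant $C_1$, we always have $|\Delta|\le B:=\mathcal L^{C_1}/\eta$. For any unit vector $e$, Hoeffding's inequality applied to the linear forms in $w$ gives
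$$\mathbb P\big(|\langle\Delta,e\rangle|>\mathcal L^{C_1}\kappa x/\eta\ \big|\ F\big)\le2ke^{-x^2}.$$
Take $h=\mathcal L^{C_2}\eta$. Since $\kappa=\eta^5$, the threshold $h^2/(pB)$ corresponds to $x=\mathcal L^{2C_2-2C_1}/(p\eta)$. For large $C_2$, both (b) and (c) follow.

Lemma 5 gives i.i.d. standard Gaussian vectors $G_i$. With $Z_i=\Sigma_i^{1/2}G_i$, we obtain, with probability at least $1-N^{-17}$,
$$y_l(i)-\Psi_{il}\preceq|t_l|\,\kappa^{1/5}N^{-1/2}\qquad\text{for all }i,l. \tag{10}$$

### 4.5 From resolvent vectors to eigenvectors

This step is deterministic on the event of Lemma 7. For real $|z|\ge1+\delta$ and $t=1/z$, put
$$\mathcal B=U^TmU,\quad \hat{\mathcal B}=U^TQU,\quad \Phi(z)=z\mathcal B^{-1},\quad \hat\Phi(z)=z\hat{\mathcal B}^{-1},\quad J(t)=QU\hat{\mathcal B}^{-1}.$$
Both $\mathcal B$ and $\hat{\mathcal B}$ are at least $I/2$. By Lemma 7 and (T5), the difference $\hat{\mathcal B}^{-1}-\mathcal B^{-1}$ and its first two $t$-derivatives are $O_*(b)$. The difference vanishes at $t=0$. Together with Lemma 7(1) and (T5), this gives
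$$\|\hat\Phi-\Phi\|+\|\partial_t(\hat\Phi-\Phi)\|\preceq b,\qquad \|J\|_{2,\infty}+\|\partial_tJ\|_{2,\infty}\preceq\nu. \tag{11}$$
Direct computation and the resolvent identity give
$$U^TJ=I,\qquad (z-H)J=U(\hat\Phi-\Theta),\qquad J(t)^TJ(t')=\frac{\hat\Phi(z)-\hat\Phi(z')}{z-z'}, \tag{12}$$
with a derivative when $z=z'$. Every eigenpair $(\lambda,\hat u)$ of $H$ with $|\lambda|\ge1+\delta$ satisfies $\hat u=J(1/\lambda)U^T\hat u$.

*Counting outliers.* If $P>0$, then $P-U\Theta U^T$ and $(U^TP^{-1}U)^{-1}-\Theta$ have the same numbers of negative and zero eigenvalues, by a Schur complement. For $z\ge1+\delta$, this compares $\mathcal A(z)$ with $\Phi(z)-\Theta$, and $z-H$ with $\hat\Phi(z)-\Theta$. Moreover,
$$\Phi'=\Phi U^T(-g')U\Phi\ge\Phi(U^TgU)^2\Phi=I .$$
So (11) gives $\Phi(1+\delta)\le\hat\Phi(z)\le\Phi(1+3\delta)$ for $z\in[1+\frac32\delta,1+\frac52\delta]$.

It follows that $H$ has no eigenvalue in this interval, and that the number above it equals the number of positive $z_l$. The negative side follows by considering $-H$. Write $\hat u_a$ for the columns of $\hat U$. By (11), $\|\hat U\|_{2,\infty}\preceq\nu$.

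*Approximate eigenvectors.* Put $\beta_l=U^T\varphi_l$. Then $U\Phi(z_l)\beta_l=z_lx_l=M\varphi_l$, so $\Phi(z_l)\beta_l=\Theta\beta_l$. This identity, and the normalization of $\varphi_l$ when $z_l=z_{l'}$, give
$$\beta_l^T\,\frac{\Phi(z_l)-\Phi(z_{l'})}{z_l-z_{l'}}\,\beta_{l'}=\mathbf 1_{l=l'} .$$
Let $\tilde y_l=J(t_l)\beta_l$, and note that $y_l=Q(t_l)U\mathcal B^{-1}\beta_l$. From (11) and (12),
$$\|\tilde y_l-y_l\|_\infty\preceq\nu b|t_l|,\qquad |(H-z_l)\tilde y_l|\preceq b,\qquad \tilde y_l^T\tilde y_{l'}-\mathbf 1_{l=l'}\preceq b|t_lt_{l'}|. \tag{13}$$

*The rotation.* Set $\tilde R_{al}=\hat u_a^T\tilde y_l$ if $\hat\lambda_az_l>0$, and $\tilde R_{al}=0$ otherwise. Put $\varrho_l=\tilde y_l-\hat U\tilde Re_l$. The eigenvalues other than the outliers with the sign of $z_l$ are at distance at least $\delta|z_l|/4$ from $z_l$. So (13) gives
$$|\hat\lambda_a-z_l|\,|\tilde R_{al}|\preceq b,\qquad |\varrho_l|\preceq b|t_l|. \tag{14}$$
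Using (11) and (14), we find, in sup norm,
$$\hat U\tilde Re_l=\sum_aJ(1/\hat\lambda_a)U^T\hat u_a\tilde R_{al}=J(t_l)(\beta_l-U^T\varrho_l)+O_*(\nu b|t_l|)=\tilde y_l+O_*(\nu b|t_l|).$$

By (13) and (14), $\tilde R^T\tilde R=I+\mathcal E$ with $\mathcal E_{ll'}\preceq b|t_lt_{l'}|$. The power series shows that the entries of $(I+\mathcal E)^{-1/2}-I$ satisfy the same bound. Define the orthogonal matrix $R=\tilde R(I+\mathcal E)^{-1/2}$, and let $v_l=\hat URe_l$. Then
$$\|v_l-y_l\|_\infty\preceq\nu b|t_l|,\qquad |v_l-\tilde y_l|\preceq b|t_l|,\qquad |\hat\lambda_a-z_l|\,|R_{al}|\preceq b. \tag{15}$$
The last bound uses (14) and $|z_l-z_{l'}||t_lt_{l'}|\le2$. Since $\nu b=\kappa N^{-1/2}$, the first bound and (10) prove Theorem 1. ∎

## 5. Proof of Theorem 2

Since $\nu\le\kappa$, the hypothesis implies $\sqrt N\nu^2\le\kappa^{4/5}$.

*The residual matrix.* Let $\hat P=\hat U\hat U^T$ and
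$$D=\hat W-W=(I-\hat P)M-\hat PW .$$
The matrix $(I-\hat P)M=\hat W-(I-\hat P)W$ has norm at most $4$, and it vanishes on $\operatorname{col}(U)^\perp$. Each $\hat u_a$ has the form $Q(t')Uc$ with $|c|\le2$, and
$$Q(t)WQ(t')=\frac{Q(t)-Q(t')}{t-t'} .$$
Lemma 7(1) and (T5) therefore give, for $|t|\le t_0$,
$$|DQ(t)e_i|\le4|U^TQ(t)e_i|+|\hat U^TWQ(t)e_i|\preceq\nu. \tag{16}$$
We have $\|\hat W\|\le1+\frac32\delta$ and $|\hat\lambda_a|\ge1+\frac52\delta$. The resolvent identity, (16) and Lemma 7(2) yield
$$\frac1{[(\hat\lambda_a-\hat W)^{-1}]_{ii}}=\frac1{g_i(\hat\lambda_a)}+O_*(b+\nu).$$

*The bias.* Column $a$ of $\hat X-M\hat U$ is therefore $\mathcal A(\hat\lambda_a)\hat u_a+O_*(\nu b+\nu^2)$ in sup norm. When $\hat\lambda_az_l>0$, the matrix $\mathcal A(\hat\lambda_a)-\mathcal A(z_l)$ is diagonal with entries $\preceq|\hat\lambda_a-z_l|$. By (15) and $\mathcal A(z_l)\varphi_l=0$,
$$(\hat X-M\hat U)Re_l=\frac{v_l-\varphi_l}{g(z_l)}-M(v_l-\varphi_l)+O_*(\nu b+\nu^2).$$
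Since $M\varphi_l=M\tilde y_l$,
$$M(v_l-\varphi_l)=(H-z_l)v_l-(H-z_l)\tilde y_l+(z_l-W)(v_l-\tilde y_l).$$
By (13) and (15), this vector has norm $\preceq b$. It lies in $\operatorname{col}(U)$, so its entries are $O_*(\nu b)$. With (10) and (15), we conclude that
$$\|(\hat X-M\hat U)R-Z\|_{2,\infty}\preceq\kappa^{1/5}N^{-1/2}. \tag{17}$$

*The covariance.* The matrix $R^T\hat\Sigma_iR$ is the Gram matrix of the vectors $(\hat W_{ij}v_l(j))_j$, $l\le k$. Each differs from $(W_{ij}y_l^{(i)}(j))_j$ in Euclidean norm by at most
$$|De_i|\,\|v_l\|_\infty+|We_i|\,\|v_l-y_l\|_\infty+b\,|y_l-y_l^{(i)}|\preceq\nu^2+b\nu .$$
Conditionally on $W^{(i)}$, Bernstein's inequality gives
$$\sum_j(W_{ij}^2-S_{ij})\,y_l^{(i)}(j)\,y_{l'}^{(i)}(j)\preceq\kappa/N .$$
By Lemma 7(4), $N\|R^T\hat\Sigma_iR-\Sigma_i\|\preceq\kappa^{2/3}$. Together with (17), this proves the first assertion with $G_i=\Sigma_i^{-1/2}Z_i$.

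*The projection.* Gaussian tail bounds give $\|U^TZ\|\preceq N^{-1/2}$ whp. So (17) implies
$$\|UU^T\hat X-M\hat U\|_{2,\infty}=\|UU^T(\hat X-M\hat U)\|_{2,\infty}\preceq\nu\kappa^{1/5}.$$
This proves the second assertion.

For (2), let $f$ and $\bar F$ be the density and survival function of $|G_i|$. Then
$$\bar F(x)/f(x)\ge\int_0^\infty e^{-xs-s^2/2}\,ds\ge1/(x+1).$$
So $\max_{i\in\mathcal I}|G_i|$ has density at most $x+1$ at $x$. This maximum is $O_*(1)$ whp, and (2) follows after enlarging $C$.

Since $R$ does not mix signs, the proof restricts to the positive outliers. ∎

The sufficient condition stated after the theorem follows from Lemma 7(4) and (15). They give $\Sigma_i=\sum_jS_{ij}V_jV_j^T+O_*(\kappa^{2/3}/N)$, where $V=\hat UR$ satisfies $V^TV=I$. For the positive outliers of a dilation, each block contributes $I/2$ to $V^TV$.

## 6. Proof of Corollary 3 and the example

We compute (1) for the dilation of $Y$ before rescaling; all formulas are covariant under scaling. Taking $x=n_1^{-1/2}$ on the first block and $x=n_2^{-1/2}$ on the second shows that $\rho(S)\le\sqrt{n_1}+\sqrt{n_2}$.

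The vector $g$ takes two values, which satisfy
$$1/g_1=z-n_2g_2,\qquad 1/g_2=z-n_1g_1 .$$
The root equation is $g_1g_2=s_l^{-2}$. For $s_l>(n_1n_2)^{1/4}$, its positive solution satisfies
$$z_l^2=(\sqrt{n_1}+\sqrt{n_2})^2+\big(s_l-\sqrt{n_1n_2}/s_l\big)^2,\qquad g_1(z_l)=\tau_l .$$

Put $\bar\alpha_l=(1-n_2g_2(z_l)^2)^{1/2}$. Then $\alpha_l^2/g_1=\bar\alpha_l^2/g_2$. Hence
$$\varphi_l=(\alpha_lU_\star e_l,\ \bar\alpha_lV_\star e_l)/\sqrt2$$
lies in $\ker\mathcal A(z_l)$. Differentiating and adding the two equations for $g$ gives $\alpha_l^2(1/g_1)'+\bar\alpha_l^2(1/g_2)'=2$, which is the required normalization.

Substitution in (1) shows that the block of $\Sigma_i$ belonging to positive roots is $I/2$. The corresponding upper block of $\sqrt2\Psi$ is therefore $U_\star\operatorname{diag}(\alpha)+G\operatorname{diag}(\tau)$.

Apply (T4) to the entries of $E$ with $T=N^{2/q+c/2}$. This changes $E$ with probability $O(N^{-qc/2})$. After dividing by $\sqrt{n_1}+\sqrt{n_2}$, Theorem 1 applies with $K=1$, $\kappa\le\sqrt2N^{-c/2}$ and $\delta=N^{-3c'}$. In these units $t_l/\sqrt N\le\sqrt2\tau_l$. For small $c'$, this proves (3) with $R$ in place of $R_\star$.

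By (15), $U_\star^T\hat U_\star R=\operatorname{diag}(\alpha)+O_*(bt_r)$. The standard perturbation bound for polar factors gives $\|R_\star-R\|\preceq bt_r/\alpha_r$. Replacing $R$ by $R_\star$ thus costs $O_*(\kappa\tau_r/\alpha_r)$ in $\ell_{2,\infty}$. Since $\alpha_r\ge N^{-Cc'}$, this proves (3).

For (4), the variable $|\operatorname{diag}(\tau)G_i|^2/(2\tau_r^2)$ is the sum of a Gamma$(\ell/2)$ variable and the independent variable $\sum_{l\le r-\ell}\tau_l^2G_{il}^2/(2\tau_r^2)$. Conditioning on the latter and using dominated convergence shows that its tail at $x\to\infty$ is asymptotic to
$$\frac{x^{\ell/2-1}e^{-x}}{\Gamma(\ell/2)}\prod_{l\le r-\ell}(1-\tau_l^2/\tau_r^2)^{-1/2}.$$
This holds uniformly under the separation assumption. Independence of the rows and (3) give (4). ∎

In the example, put $a=\sqrt{2\log n}$, $\beta=a-\log(\pi\log n)/(2a)$ and $h=\theta-\sqrt{\theta^2-1}$. The statistic of [CC] is
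$$T_n=a\big(s_1\|\hat U_\star R_\star-U_\star\|_{2,\infty}-\beta\big).$$
By (3), after changing signs of the $G_i$, it equals $a(\max_i|G_i-h|-\beta)+o_{\mathbb P}(1)$. We have $2n\,\mathbb P(G_1>\beta+y/a)-e^{-y}\to0$, uniformly for $y$ bounded below. Apply this with $y=x+\log\cosh(ha)\pm ha$ and add the two tails. This gives
$$n\,\mathbb P\big(|G_1-h|>\beta+(x+\log\cosh(ha))/a\big)\to e^{-x},$$
which proves (5).

## 7. Proof of Theorem 4

Near the edge, resampling one row moves the eigenvector mostly along a few other eigenvectors, and white noise cannot hide this movement. We use Gaussian noise with covariance $(z-H)^{-1}$ instead.

Apply (T4) with $q=\log^2N$. This changes $W$ with superpolynomially small probability, and lets us assume $|W_{ij}|\le b=C\log^2N/\sqrt N$.

Fix a sufficiently small absolute $\epsilon>0$. If $\theta\ge1+N^{-100\epsilon}$, apply Theorem 1 to $H/2$, with $\delta$ of order $N^{-200\epsilon}$. Before rescaling, the only root is $\theta+1/\theta$. There $g=1/\theta$, $\varphi=\sqrt{1-\theta^{-2}}\,u$ and $\Sigma_i=1/N$. This proves the theorem in that range.

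Assume now that $\theta\le1+N^{-100\epsilon}$. It suffices to couple $\pm\sqrt N\hat u$ with $G$ to within $O(N^{-\epsilon})$ in sup norm. Put
$$\omega=\max(\theta-1,\ N^{-1/3+\epsilon}),\qquad z_{[s]}=1+s\omega+\frac1{1+s\omega},\qquad z=z_{[3]},\qquad d_*=\omega^2N^{-6\epsilon}.$$
Write $X\prec Y$ if $|X|\le N^{\epsilon'}Y$ whp for every $\epsilon'>0$. Unless stated otherwise, estimates below hold whp.

Let $\sigma_1\ge\sigma_2\ge\cdots$ be the eigenvalues of $W$, and let $c_j$ be the overlaps of its eigenvectors with $u$. Let $\mathcal G(x)=(x-W)^{-1}$. We use three published facts.

- **(W1)** $\sigma_1-2\prec N^{-2/3}$ and $\sigma_2-2\prec N^{-2/3}$, by rigidity [EYY].
- **(W2)** For fixed $s>0$ and deterministic unit vectors $a,a'$, we have $a^T\mathcal G(z_{[s]})a'-a^Ta'/(1+s\omega)\prec(N\omega)^{-1/2}$. This is the isotropic law outside the spectrum [BEKYY, Theorem 2.15]. The error is $o(\omega)$.
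- **(W3)** With probability $1-o(1)$, we have $\sigma_1-\sigma_2\ge N^{-2/3-\epsilon}$ and $c_1^2\ge N^{-1-\epsilon}$. These follow from edge universality [EYY, BEY] and from $Nc_1^2\Rightarrow\chi_1^2$ [BY, Theorem 1.2].

### Step 1: resolvent bounds

Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $H$, and let $\mathcal R=(z-H)^{-1}$. For $s=2,3$, (W2) gives $1-\theta u^T\mathcal G(z_{[s]})u\ge\omega/2$. Hence $\lambda_1<z_{[2]}$. The Sherman–Morrison formula gives
$$[(z_{[s]}-H)^{-1}]_{ii}=1+O(\omega),\qquad u^T\mathcal Ru\le C/\omega .$$
We also have $\|\mathcal R\|\le C/\omega^2$ and $z-\lambda_2\le z-\sigma_2\le C\omega^2$. Since
$$\mathcal R^2\le\frac{(z_{[2]}-H)^{-1}-\mathcal R}{z-z_{[2]}},$$
we get $(\mathcal R^2)_{ii}\le C/\omega$. In the same way, $u^T\mathcal G(z)^2u\le C/\omega$.

Fix $i$. Let $H^{(i)}$ be the minor, with eigenvalues $\mu_1\ge\mu_2\ge\cdots$ and eigenvectors $v_j$. Put $\mathcal R^{(i)}=(z-H^{(i)})^{-1}$. Let $w$ and $\bar w=w+\theta u(i)u_{-i}$ be column $i$ of $W$ and of $H$, with entry $i$ removed. Schur's formulas give $\mathcal R^{(i)}\le\mathcal R$ after padding with zeros, and
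$$\bar w^T\mathcal R^{(i)}\bar w=z-H_{ii}-\frac1{\mathcal R_{ii}}=1+O(\omega),\qquad |\mathcal R^{(i)}\bar w|^2\le\frac{(\mathcal R^2)_{ii}}{\mathcal R_{ii}^2}\le\frac C\omega. \tag{18}$$
Since $v_1v_1^T\le(z-\mu_1)\mathcal R^{(i)}$ and $\mu_1\ge\lambda_2$,
$$\|v_1\|_\infty\le C\omega,\qquad \langle u_{-i},v_1\rangle^2\le C\omega. \tag{19}$$

### Step 2: the spectral gap

We claim that $\lambda_1-\lambda_2\ge4d_*$ with probability $1-o(1)$, and whp if $\omega>N^{-1/3+\epsilon}$.

In the latter case, (W2) gives $\theta u^T\mathcal G(z_{[1/2]})u>1$. Hence $\lambda_1>z_{[1/2]}$, whereas $\lambda_2\le\sigma_1\le2+o(\omega^2)$. This proves the claim in that case.

Now let $\omega=N^{-1/3+\epsilon}$, and work on the event in (W3). We may assume that $\lambda_1-\lambda_2<(\sigma_1-\sigma_2)/2$. Then $\theta>0$ and $(\sigma_1+\sigma_2)/2<\lambda_2<\sigma_1<\lambda_1$, where the last two inequalities are strict because $c_1\ne0$. Both $\lambda_1$ and $\lambda_2$ solve $\sum_jc_j^2/(\lambda-\sigma_j)=1/\theta$. Subtracting these two equations gives
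$$\frac{4c_1^2}{(\lambda_1-\lambda_2)^2}\le\sum_{j\ge2}\frac{c_j^2}{(\lambda_2-\sigma_j)^2}\le CN^{6\epsilon}\,u^T\mathcal G(z)^2u\le\frac{CN^{6\epsilon}}\omega .$$
Thus $\lambda_1-\lambda_2\ge cN^{-2/3-3\epsilon}\ge4d_*$.

Next we show that
$$0\le\lambda_j-\mu_j\le C\omega^3\qquad(j=1,2). \tag{20}$$
The lower bound is interlacing. If $\mu_j<x<\lambda_j$, then $x-H$ has more negative eigenvalues than $x-H^{(i)}$, so the Schur complement is negative. For $x$ close to $\lambda_j$, (18) gives
$$2-o(1)\le x-H_{ii}<\sum_{n\ge j}\frac{\langle\bar w,v_n\rangle^2}{x-\mu_n}\le\bar w^T\mathcal R^{(i)}\bar w+(z-x)\Big(1+\frac{z-x}{x-\mu_j}\Big)|\mathcal R^{(i)}\bar w|^2 .$$
The right side is at most $1+C\omega+C\omega^3/(x-\mu_j)$. This proves (20).

Let $f:\mathbb R\to[0,1]$ be 1-Lipschitz, with $f=0$ on $(-\infty,2]$ and $f=1$ on $[3,\infty)$. Put
$$\chi=f\big((\lambda_1-\lambda_2)/d_*\big),\qquad \chi'=f\big((\mu_1-\mu_2)/d_*\big).$$
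Then $\mathbb P(\chi=1)\to1$. If $\omega>N^{-1/3+\epsilon}$, then $\chi=\chi'=1$ whp. Otherwise, (20) gives $|\chi-\chi'|\le CN^{6\epsilon}\omega$. In both cases,
$$|\chi-\chi'|\le CN^{-1/3+7\epsilon},\qquad \omega\sqrt N\,|\chi-\chi'|\le CN^{-1/6+8\epsilon}. \tag{21}$$
Also by (20), $\chi+\chi'>0$ implies $\mu_1-\mu_2\ge d_*$.

### Step 3: leaving one row out

Give $\hat u$ a uniform sign independent of $H$. Choose $v=\pm v_1$ so that $a:=\langle\hat u_{-i},v\rangle\ge0$, breaking ties uniformly. The sign of $v$ is uniform given $H$. Hence $F=(H^{(i)},v)$ is independent of $w$.

Suppose that $\mu_1-\mu_2\ge d_*$, and define
$$T(x)=\sum_{n\ge2}\frac{v_nv_n^T}{x-\mu_n}\qquad(\mu_1\le x\le z).$$
These matrices commute with $\mathcal R^{(i)}$, and $0\le T(x)\le CN^{6\epsilon}\mathcal R^{(i)}$. The eigenvector equation reads
$$\hat u_{-i}=av+\hat u(i)\,T(\lambda_1)\bar w,\qquad \hat u(i)\big(\lambda_1-H_{ii}-\bar w^TT(\lambda_1)\bar w\big)=a\langle\bar w,v\rangle. \tag{22}$$
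Comparing eigenvalue by eigenvalue and using (18),
$$|\bar w^T(T(\lambda_1)-\mathcal R^{(i)})\bar w|\le CN^{6\epsilon}\omega^2|\mathcal R^{(i)}\bar w|^2\le CN^{6\epsilon}\omega .$$
So the bracket in (22) is $1+O(N^{6\epsilon}\omega)$.

Hoeffding's inequality gives $\sqrt N\langle w,v\rangle\prec1$. By (19), $\sqrt N\langle\bar w-w,v\rangle\prec\omega^{1/2}$. It follows that $\sqrt N\hat u(i)\prec1$, and then
$$1-a\le\hat u(i)^2\big(1+|T(\lambda_1)\bar w|^2\big)\prec\frac{N^{12\epsilon}}{N\omega},\qquad \sqrt N\big(\hat u(i)-\langle w,v\rangle\big)\prec\omega^{1/2}. \tag{23}$$

Given $F$, the sum $\sqrt N\langle w,v\rangle$ has variance one. By (19), its summands are $\prec\omega$. By (T2) and (23), there is a standard Gaussian $\gamma$, independent of $F$, with
$$\chi\big(\sqrt N\hat u(i)-\gamma\big)\prec\omega^{1/2}. \tag{24}$$

### Step 4: applying Lemma 5

Given $H$, sample $\phi\sim N(0,\mathcal R)$, independently of the sign and of $\gamma$. Gaussian conditioning gives
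$$\phi_{-i}=\phi(i)\,\mathcal R^{(i)}\bar w+(\mathcal R^{(i)})^{1/2}\zeta',$$
where $\zeta'$ is standard Gaussian and independent of $(H,\hat u,F,\gamma,\phi(i))$. On the exceptional event where $z-H$ is not positive definite, take $\phi=0$ and sample $\zeta'$ afresh.

Let $\zeta_0$ be another independent standard Gaussian. Set $\eta=N^{-2\epsilon}$, $h=N^{-\epsilon}$, and
$$Y_0=\chi+\eta\zeta_0,\qquad Y_j=\chi\sqrt N\hat u(j)+\eta\phi(j),\qquad A_j=\min(1,\max(0,Y_0)).$$
Since $\phi(i)\prec1$, (24) gives $|Y_i-A_i\gamma|\le h$ whp. By (22),
$$Y_0=\chi'+\eta(\Delta_0+\zeta_0),\qquad (Y_j)_{j\ge1,\,j\ne i}=\chi'\sqrt Nv+\eta(\mathcal R^{(i)})^{1/2}(\Delta'+\zeta'),$$
where $\eta\Delta_0=\chi-\chi'$ and
$$\eta\Delta'=(\mathcal R^{(i)})^{-1/2}\Big[\sqrt N(\chi a-\chi')v+\chi\sqrt N\hat u(i)\,T(\lambda_1)\bar w+\eta\phi(i)\,\mathcal R^{(i)}\bar w\Big].$$
We interpret $T$ as zero when $\mu_1-\mu_2<d_*$, in which case $\chi=\chi'=0$ whp. Conditions (a) and (b) of Lemma 5 now hold with $\Delta=(\Delta_0,\Delta')$ and $\zeta=(\zeta_0,\zeta')$.

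To verify (c), we simplify $\eta\Delta'$ in three steps.

- Its first term has norm at most $C\omega\sqrt N|\chi a-\chi'|$. By (21) and (23), this is $\prec N^{-1/6+8\epsilon}$.
- By (18) and (20), replacing $T(\lambda_1)$ by $T(\mu_1)$ costs $\prec\omega^3N^{12\epsilon}|(\mathcal R^{(i)})^{3/2}\bar w|\le CN^{12\epsilon}\omega^{3/2}$.
- Since $u^T\mathcal Ru\le C/\omega$, replacing $\bar w$ by $w$ costs $\prec N^{6\epsilon}(N\omega)^{-1/2}$.

Each error is at most $N^{-100\epsilon}$. Therefore, in Euclidean norm,
$$\eta\Delta'=\chi\sqrt N\hat u(i)\,P_1w+\eta\phi(i)\,P_2w+O(N^{-100\epsilon}),$$
where $P_1=(\mathcal R^{(i)})^{-1/2}T(\mu_1)$ and $P_2=(\mathcal R^{(i)})^{1/2}$ depend only on $F$. Whp the two scalar coefficients are at most $N^{\epsilon/2}$ in modulus. By Step 1,
$$|P_jw|\le CN^{6\epsilon},\qquad \|P_j\|\le CN^{6\epsilon}/\omega\le CN^{1/3+5\epsilon}.$$

Redefine $\Delta=0$ where any of these estimates, or (21), fails. Then $|\Delta|\le B:=N^{9\epsilon}$. Let $e=(e_0,e')$ be a unit vector. The event $|\langle\Delta,e\rangle|>h^2/(pB)$ forces $|\langle w,P_je'\rangle|>N^{-14\epsilon}$ for $j=1$ or $j=2$. By Hoeffding's inequality, its conditional probability given $F$ is at most
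$$4\exp(-N^{1/3-39\epsilon})\le\exp\big(-p^2(B^2+1)\big).$$
This is condition (c).

Lemma 5 gives $G\sim N(0,I_N)$ with $\chi\|\sqrt N\hat u-G\|_\infty\le CN^{-\epsilon}$ with probability $1-o(1)$. Since $\mathbb P(\chi=1)\to1$, Theorem 4 follows. ∎
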